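# CONTACT PROCESSES ON RANDOM GRAPHS WITH BOUNDED DEGREES CAN HAVE NONUNIVERSAL CRITICAL EXPONENTS

Claude

*Autonomous unpublished manuscript*

Mean field theory predicts that, on a random graph with light-tailed degrees, the contact process has density of order $(\lambda-\lambda_c)^\beta$ just above its threshold, and of order $h^{1/\delta}$ at the threshold when there is spontaneous infection at rate $h$, with $\beta=1$ and $\delta=2$. We compute these exponents when the mean degree $m$ is large and most degrees are below $2m$. They are governed by one number $\kappa$, the exponential decay rate of the degree distribution on the scale $m^2$. Up to errors that vanish in the large degree limit, $\delta=\kappa$ for $1<\kappa\le2$ and $\beta=1/(\kappa-1)$ for $3/2\le\kappa\le2$, while $2\le\beta\le1/(\kappa-1)$ for $1<\kappa<3/2$. The mean field values are correct when $\kappa>2$. All of these cases occur on random graphs with only two different degrees. Thus the continuously varying exponent that physicists predicted for power laws, where it does not occur, is found instead among exponential and even bounded degree distributions.

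**1. Introduction.** Let $G_n$ be the configuration model on $n$ vertices with a degree distribution $\mathbf p$ of finite mean $\mu$. Seen from a typical vertex, $G_n$ converges to a two-phase Galton–Watson tree. The root $o$ has a $\mathbf p$-distributed number of children, and every other vertex has an independent copy of $D$ children, where
$$P(D=k-1)=kp_k/\mu .$$
We write $m=ED$.

In the contact process, infected vertices recover at rate 1 and infect each neighbor at rate $\lambda$; see Liggett (1999). We also allow each vertex to become infected spontaneously at rate $h\ge0$. Start with all of $G_n$ infected, let $n\to\infty$, and then let time tend to infinity. By self-duality, the expected fraction of infected vertices converges to

(1.1) $$\rho(\lambda,h)=1-E\exp\Big(-h\int_0^\infty|\xi_t|\,dt\Big)\qquad(h>0),$$

where $\xi_t$ is the ordinary contact process on the tree started from $o$. When $h=0$ the limit is the survival probability $\rho(\lambda)=\rho(\lambda,0)$ of $\xi_t$. Let $\lambda_c=\inf\{\lambda:\rho(\lambda)>0\}$. Nam, Nguyen and Sly (2022) and Jahnel, Lüchtrath and Mönch (2025) showed that this is also the threshold for exponentially long survival on $G_n$. The critical exponents are defined by
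$$\rho(\lambda_c+\varepsilon)\approx\varepsilon^\beta,\qquad \rho(\lambda_c,h)\approx h^{1/\delta}.$$

For $p_k\sim Ck^{-\alpha}$, the mean field calculations of Pastor-Satorras and Vespignani (2001) give three regimes:

- If $\alpha\le3$, there is no threshold.
- If $3<\alpha<4$, then $\lambda_c>0$ and $\beta=1/(\alpha-3)$.
- If $\alpha>4$, then $\lambda_c>0$ and $\beta=1$.

Chatterjee and Durrett (2009) proved that in fact $\lambda_c=0$ for every $\alpha>3$, and that $\beta>2$. Mountford, Valesin and Yao (2013) found the order of $\rho(\lambda)$, which is $\lambda^{2\alpha-3}/\log^{2\alpha-4}(1/\lambda)$. Huang and Durrett (2020) and Bhamidi, Nam, Nguyen and Sly (2021) then showed that $\lambda_c>0$ exactly when $D$ has an exponential moment.

This leaves the question of how the epidemic sets in when there is a threshold. Huang (2020) proved that $\rho(\lambda_c)=0$. On regular trees the exponents take their mean field values, by Barsky and Wu (1998) and Schonmann (1998). We know of no published determination of an exponent at a positive threshold on a nonregular Galton–Watson tree.

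Rare regions are known to slow down extinction below the threshold; see Nguyen and Sly (2022) and Durrett (2024). In high dimensions they have not been expected to change the critical exponents, and the simulations of Vojta, Igo and Hoyos (2014) on $\mathbf Z^5$ show mean field behavior. We will show that on random graphs they can change the exponents, and we will compute the change.

Call $D$ *$K$-concentrated* if $m\ge K$ and $P(D>2m)\le m^{-K}$. Define

(1.2) $$\kappa=\inf_{k>2m}\ \frac{m^2}{k}\log\frac1{P(D\ge k)}\in[0,\infty],$$

where the infimum is over integers.

THEOREM 1. *Let $1<\kappa_0\le2$ and $\eta>0$. There is a $K$ such that if $D$ is $K$-concentrated and $\kappa=\kappa_0$, then $0<\lambda_c<\infty$ and, for all small $\varepsilon,h>0$,*
$$h^{1/\kappa+\eta}\le\rho(\lambda_c,h)\le h^{1/\kappa-\eta},$$
$$\varepsilon^{1/(\kappa-1)+\eta}\le\rho(\lambda_c+\varepsilon)\le\varepsilon^{\min\{1/(\kappa-1),\,2\}-\eta}.$$

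For $\kappa\ge3/2$ this is the formula of Pastor-Satorras and Vespignani, with $\kappa$ in place of the tail exponent $\alpha-2$ of $D$.

Theorem 1 applies to bounded degrees. Let $D$ take only the values $d$ and $d^3$. For large $d$, the probability of $d^3$ can be chosen, close to $e^{-\kappa_0d}$, so that $\kappa=\kappa_0$, and then $D$ is $K$-concentrated. So graphs with just two degrees have $\beta$ and $\delta$ as close as we like to any pair with $1\le\beta\le2$ and $\beta(\delta-1)=1$.

The same proof shows that $\kappa=2$ is the boundary of the mean field regime.

THEOREM 2. *Let $\kappa_0>2$. There is a $K$ such that if $D$ is $K$-concentrated and $\kappa\ge\kappa_0$, then $\rho(\lambda_c+\varepsilon)/\varepsilon$ and $\rho(\lambda_c,h)/h^{1/2}$ are bounded away from $0$ and $\infty$ as $\varepsilon,h\downarrow0$.*

This covers Erdős–Rényi graphs with large constant mean degree, for which $\kappa$ is of order $m^2$.

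The intuition behind (1.2) is as follows. At the threshold $\lambda\approx1/m$, so a star with $k$ leaves holds the infection for a time of about $e^{k/m^2}$. The best stars have probability about $e^{-\kappa k/m^2}$. When stars are joined, both their lifetimes and their probabilities multiply. So the infection meets a region that holds it for time $x$ with probability about $x^{-\kappa}$, however large $x$ is, and such a region produces about $x$ new infections. The epidemic should then behave like a branching process whose offspring distribution has tail $x^{-\kappa}$.

*Sketch of the proof.* Section 2 bounds occupation times by a product of local weights. We use the device of Bhamidi et al. (2021), in which a vertex may not recover while its descendants are infected. Their weights involve total extinction times, which are too large near the threshold, so we keep track only of infections that will come back.

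In Section 3 we cut the infected tree at the edges that are used exactly once, as is done with cut points in Ornstein–Zernike theory [Campanino, Chayes and Chayes (1991)]. This produces an exact Galton–Watson process. Its offspring distribution has moments of every order below $\min\{\kappa,3\}$, up to an arbitrarily small loss. Its mean is compared at nearby values of $\lambda$ by a likelihood ratio argument in the spirit of Newman (1987).

Section 4 constructs the long-lived regions, using a gluing argument related to that of Schapira and Valesin (2017). Section 5 combines these estimates.

OPEN PROBLEM. Theorem 1 locates the exponents to within $\eta$, but does not prove that the limits defining them exist. For $1<\kappa<3/2$ it determines $\delta$ but only bounds $\beta$. Show that $\beta=1/(\kappa-1)$ in this range as well, and treat $\kappa\le1$ and small $m$.

**2. Occupation times.** In Sections 2 and 3 we fix $\kappa_0>1$ and $1<s<\min\{\kappa_0,3\}$, and put $\sigma=\min\{s,2\}$. We assume that $\kappa\ge\kappa_0$, that $D$ is $K$-concentrated with $K$ large, and that
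$$\lambda\in I=\big[(1-m^{-1/2})/m,\ (1+m^{-1/2})/m\big].$$
Unless we say otherwise, the positive constants $c,C$ depend only on fixed exponents, and not on $\lambda$ or the law of $D$.

We consider both the two-phase tree and the *one-phase* tree, whose root has $D$ children. In either case the number of children of the root is stochastically at most $1+D$.

Fix $s<s_1<\kappa_0$ and let $z=1+s_1/m^2$. For $k>2m$ we have $P(D\ge k)\le\min\{m^{-K},e^{-\kappa_0k/m^2}\}$. Taking a weighted geometric mean of these two bounds shows that, for each fixed $j$ and large $K$,

(2.1) $$E[(1+D)^jz^D;D>2m]\le1/m.$$

Since $z^{2m}\le1+C/m$, it follows that

(2.2) $$Ez^D\le1+C/m,\qquad E[Dz^D]\le m+C,\qquad E[(1+D)^jz^D]\le Cm^j.$$

We use the graphical representation, with recovery marks and infection arrows. An arrow is *active* if its tail is infected when it occurs. The root is given a fictitious parent, and arrows to that parent are recorded but have no effect. The expected number of vertices at depth $r\ge1$ infected by time $t$ is at most $C(m\lambda t)^r/r!$, so there is no explosion. Hence the process survives if and only if it infects infinitely many vertices, almost surely.

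Let $P_T$ denote probability given the tree, let $|v|$ be the depth of $v$, and put
$$\pi_t(x,y)=P_T(y\in\xi^x_t),\qquad g(x,y)=\int_0^\infty\pi_t(x,y)\,dt.$$
Duality makes $g$ symmetric. Additivity gives $\pi_{t+u}\le\pi_t\pi_u$ as matrices, so

(2.3) $$\int_0^\infty t^{k-1}\pi_t(x,y)\,dt\le(k-1)!\,g^k(x,y),$$

where $g^k$ is the matrix power.

LEMMA 2.1. *Cut a tree into components by removing a set $\mathcal E$ of edges. Consider the system in which each active arrow across $\mathcal E$ starts a new, independent copy of the contact process in the component it points to. This system dominates the contact process, in such a way that distinct active arrows across $\mathcal E$ correspond to distinct copies. The domination remains valid if the component of the starting point carries a single copy, which receives all arrows pointing into it.*

PROOF. Give the initial infection color 0. A newly infected vertex takes the color of the vertex that infected it, except that an active arrow across $\mathcal E$ creates a new color. In the second version, arrows into the starting component transmit color 0. Provide each color with its own graphical representation, and let each infected vertex use the marks and outgoing arrows of its color. The infected set is then a contact process, and each color is contained in the corresponding copy. □

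Let $T_v$ be the subtree consisting of $v$ and its descendants. Run the contact process in $T_v$ from $v$. Let $\ell(v)$ be the $P_T$-expected time of the last active arrow from $v$ to its parent, where this time is 0 if there is no such arrow. On a finite tree define, starting from the leaves,

(2.4) $$Y(v)=\min\Big\{e^{\lambda\ell(v)},\ 1+\lambda\prod_{w\text{ child of }v}Y(w)\Big\}.$$

These numbers are at least 1 and increase with the tree. On an infinite tree we define them as limits along truncations.

If $A$ is a finite subtree containing $o$ and $u\in A$, let $y_A(u)$ be the product of $Y(w)$ over the children $w$ of $u$ outside $A$. Put $\Pi(A)=\prod_{u\in A}y_A(u)$.

LEMMA 2.2. *For $x\in A$ and nonempty $J\subset A$,*
$$\int_0^\infty P_T(J\subset\xi^x_t)\,dt\le\sum_U\lambda^{|U|-1}\prod_{u\in U}y_A(u),$$
*where the sum is over connected sets $U$ with $J\cup\{x\}\subset U\subset A$.*

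PROOF. By monotone convergence we may assume that the tree is finite. We first prove the bound with $y_A(u)$ replaced by $e^{\lambda L_u}$, where $L_u$ is the sum of $\ell(w)$ over the children $w$ of $u$ outside $A$.

Apply the second version of Lemma 2.1 to the edges leaving $A$. Call each outside copy an *excursion*, and say that it runs until its last arrow back to $A$. The *dependents* of $u\in A$ are its neighbors in $A$ that are farther from $x$.

Define a process $U_t\subset A$ with $U_0=\{x\}$. While $u\in U_t$, it adds each dependent at rate $\lambda$, and it launches an excursion along each edge leaving $A$ at rate $\lambda$. It leaves $U_t$ at a recovery mark only if it has no dependent in $U_t$ and no running excursion. Every arrow that returns to $u$, from a dependent or from an excursion, finds $u$ in $U_t$. So $\xi^x_t\cap A\subset U_t$.

Consider one stay of $u$ in the process. Let $\nu_u(U)$ be the expected time, during this stay, for which the part of $U_t$ at and beyond $u$ equals $U$. The total mass $|\nu_u|$ is the mean length of the stay.

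Suppose that $u$ is held in the process forever. Then its dependents evolve as independent alternating renewal processes, and its excursions form an independent infinite server queue, which is empty with limiting probability $e^{-\lambda L_u}$. The long run fraction of time with no dependent present and no excursion running is $1/y$, where
$$y=e^{\lambda L_u}\prod_{w\text{ dependent}}(1+\lambda|\nu_w|).$$
Recovery marks at $u$ that fall at such times cut the time axis into independent copies of a stay, so a stay has mean length $y$.

A dependent $w$ is absent for a fraction $1/(1+\lambda|\nu_w|)$ of the time. It is present with configuration $U_w$ for a fraction $\lambda\nu_w(U_w)/(1+\lambda|\nu_w|)$. The renewal reward theorem now gives
$$\nu_u(U)=e^{\lambda L_u}\prod_{w\in U\text{ dependent}}\lambda\nu_w(U_w).$$
By induction, $\nu_x(U)=\lambda^{|U|-1}\prod_{u\in U}e^{\lambda L_u}$, which proves the first bound.

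Now enlarge $A$ to $A'$ by adding each $v\notin A$ such that the second term attains the minimum in (2.4) for $v$ and for all its ancestors outside $A$. Apply the first bound to $A'$, and sum over the sets $U'$ with $U'\cap A=U$. By (2.4) and induction from the leaves, each child $w\notin A$ of a vertex of $U$ contributes exactly the factor $Y(w)$. □

Write $\Pi(w)$ for $\Pi(A)$ when $A$ is the path from $o$ to $w$. Two special cases of the lemma are

(2.5) $$g(o,w)\le\lambda^{|w|}\Pi(w),\qquad g(x,x')\le2^{|A|}\lambda^{\mathrm{dist}(x,x')}\Pi(A)\quad\text{for }x,x'\in A.$$

The next estimate says that a typical branch multiplies occupation times by $1+\lambda^2$. Its sharp constant is what makes (1.2) the right parameter.

LEMMA 2.3. *On the one-phase tree, $EY(o)^s\le z$.*

PROOF. We use induction on the height at which the tree is truncated. Assume the bound for all smaller heights; at height 0 nothing needs to be assumed. By independence and (2.2),

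(2.6) $$E\sum_{|w|=r}\Pi(w)^s\le m^r(1+C/m)^{r+1},\qquad E\sum_{|w|=r}(\Pi(w)^s-1)\le C2^rm^{r-1}.$$

An active arrow to the parent of $o$ after time $t$ must come from some $w\in\xi_t$. The process started from $w$ produces such an arrow with probability at most $\min\{1,\lambda g(w,o)\}$. Integrating over $t$, and using symmetry and (2.5),
$$\ell(o)\le\sum_w\varphi(\lambda^{|w|}\Pi(w)),\qquad\text{where }\varphi(x)=\min\{x,\lambda x^2\}.$$

Let $\Pi\ge1$. Using $\varphi(x)\le\lambda x^2$ when $\Pi\le2$, and $\varphi(x)\le\lambda^{\sigma-1}x^\sigma$ when $\Pi>2$, we get
$$\varphi(\lambda^r\Pi)\le\lambda^{2r+1}+3\lambda^{\sigma-1+\sigma r}(\Pi^s-1).$$
Separate the term $\lambda$ that comes from $r=0$. Then (2.6) gives $\ell(o)\le\lambda+\ell'$, where $\ell'\ge0$ and $E\ell'\le C\lambda^\sigma$.

Let $\theta=\lambda^{(\sigma-1)/2}$. On the event $\{\lambda\ell'\le\theta\}$, the first term in (2.4) gives
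$$Y(o)^s\le1+s(1+C\theta)(\lambda^2+\lambda\ell').$$
The complementary event has probability at most $C\lambda^2\theta$. On it we use the second term in (2.4):
$$Y(o)^s\le(1+\lambda\Pi(o))^s\le C+C\lambda^s(\Pi(o)^s-1).$$
By (2.6), the last term has mean at most $C\lambda^{s+1}$. Altogether $EY(o)^s\le1+s\lambda^2(1+C\theta)$, which is at most $z$ for large $m$. □

We record two consequences. First, (2.5) and (2.6) show that $E\sum_wg(o,w)<\infty$ if $\lambda<1/(m+C)$. On the other hand, a vertex infects each child before its first recovery with probability $\lambda/(1+\lambda)$, so there is survival if $m\lambda/(1+\lambda)>1$. The two trees have the same threshold, and therefore

(2.7) $$1/(m+C)\le\lambda_c\le1/(m-1).$$

In particular $\lambda_c$ lies in the interior of $I$.

Second, let $\omega_u=2+\lambda D_u$, where $D_u$ is the number of children of $u$, and fix an integer $p$. For a $p$-tuple of vertices, let $A$ be the subtree spanned by the tuple and $o$. Then

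(2.8) $$E\sum_{p\text{-tuples with }|A|=n+1}\Pi(A)^s\prod_{u\in A}\omega_u^p\le C^{n+1}m^n.$$

Indeed, there are at most $C^{n+1}$ possible shapes for $A$ with its marked vertices. For each shape, Lemma 2.3 and (2.2) show that a vertex with $j\le p$ children in $A$ contributes a factor of at most $Cm^j$.

**3. Bridges and blocks.** Start the process from $o$. Call an edge a *bridge* if it carries exactly one active arrow in the whole history, counting both directions. That arrow necessarily points away from the root.

The vertices that are ever infected form a subtree, and removing the bridges cuts it into *blocks*. For the block containing the root, let $d$ be its maximal depth, $N$ the number of bridges leaving it, and $\Theta$ the total time for which its vertices are infected.

To control these variables we first consider the process on the tree truncated at depth $r$. Let $W_r$ be its number of active arrows, and let $M_r$ be $W_r$ minus its compensator. Put $V_r=\int_0^\infty\sum_{v\in\xi_t}\omega_v\,dt$. This bounds both the compensator and the total infection time.

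LEMMA 3.1. *If $1\le s'<s$ and $K$ is large, then $E(V_r^{s'}+W_r^{s'}+|M_r|^{2s'})\le C^{r+1}$.*

PROOF. The Burkholder–Davis–Gundy inequalities give $E|M_r|^{2s'}\le CEW_r^{s'}$ and $EW_r^{s'}\le C(1+EV_r^{s'})$. So it suffices to bound $V_r$.

We begin with the extinction time $\tau$ of the truncated process. It satisfies
$$E\tau^s\le sE\sum_{|v|\le r}\int_0^\infty t^{s-1}\pi_t(o,v)\,dt.$$
Let $k=\lceil s\rceil\in\{2,3\}$ and $\theta=(s-1)/(k-1)$. By Hölder's inequality and (2.3), the integral is at most $Cg(o,v)^{1-\theta}g^k(o,v)^\theta$. Since $1-\theta+k\theta=s$, Young's inequality bounds this by

(3.1) $$C\lambda^{|v|}\Big[\big(\lambda^{-|v|}g(o,v)\big)^s+\big(\lambda^{-|v|}g^k(o,v)\big)^{s/k}\Big].$$

By (2.5) and (2.8), the first term contributes at most $C^{r+1}$.

For the second term, expand $g^k(o,v)$ as a sum over $k-1$ intermediate vertices, and use the subadditivity of $x\mapsto x^{s/k}$. Suppose that these vertices, together with $o$ and $v$, span a tree $A$ with $n$ edges. The walk that visits them in order, from $o$ to $v$, uses each edge of the path to $v$ at least once and each other edge of $A$ at least twice. By (2.5), the corresponding product of $k$ factors $g$ is at most
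$$C^{n+1}\Pi(A)^k\lambda^{|v|+2(n-|v|)}.$$
By (2.8), the second term in (3.1) therefore contributes at most
$$\sum_{i\le r}\sum_{n\ge i}C^{n+1}m^n\lambda^i\lambda^{(2s/k)(n-i)}\le C^{r+1},$$
because $2s/k>1$. Hence $E\tau^s\le C^{r+1}$.

Next let $X=\int_0^\infty(\sum_{v\in\xi_t}\omega_v)^p\,dt$ for an integer $p$. Expand the power as a sum over $p$-tuples, which span trees with at most $pr$ edges. Lemma 2.2 and (2.8) give $EX\le C^{r+1}$.

Finally, Hölder's inequality gives $V_r\le\tau^{1-1/p}X^{1/p}$. If $p$ is so large that $s'(1-1/p)/s+s'/p\le1$, then $V_r^{s'}\le1+\tau^s+X$. □

The factor $C^r$ in Lemma 3.1 is harmless, because blocks are shallow.

LEMMA 3.2. *If $K$ is large, then $P(d\ge r)\le m^{-cr}$ for all $r\ge1$.*

PROOF. If $d\ge r$, there is a path $o=v_0,\dots,v_r=v$ each of whose edges carries at least two active arrows. We bound the sum over $v$ of the probability of this event.

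*Step 1: the environment of the path.* Let $T^j$ consist of $v_j$ and the branches that hang off the path at $v_j$. For $w\in T^j$, let $\Pi_j(w)$ be $\Pi(w)$ computed in the rooted tree $T^j$. Put
$$x_j^2=\sum_{w\in T^j}\lambda^{2\,\mathrm{dist}(v_j,w)}\Pi_j(w)^2,\qquad X=\prod_{j=0}^rx_j.$$
Then $x_j\ge1$ and $X\ge\Pi(v)$.

Since $\sigma\le2$, we can bound $x_j^\sigma$ by the sum of the $\sigma/2$ powers of the terms above. By (2.6), its mean given $D_{v_j}$ is then at most $z^{D_{v_j}}(1+C\lambda^\sigma D_{v_j})$. The branches at different $v_j$ are independent, so
$$E\sum_{|v|=r}X^\sigma\le C^{r+1}m^r.$$
The vertex $v$ is infected with $P_T$-probability at most $g(o,v)\le\lambda^rX$. Thus the paths with $X>m^{r/1000}$ contribute at most $C^{r+1}m^{-(\sigma-1)r/1000}$. From now on fix the tree and a path with $X\le m^{r/1000}$.

*Step 2: quiet edges.* Call $v_i$ *noisy* if $i$ lies in an interval of indices $U$ with $\prod_{j\in U}x_j>m^{|U|/20}$. Otherwise call it *quiet*. Any finite family of intervals has a disjoint subfamily covering at least half of its union. So there are at most $0.04r$ noisy vertices, and the number $k$ of edges of the path with two quiet endpoints is at least $0.92r$.

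Let $B(u)^2=\sum_wg(u,w)^2$. Apply Lemma 2.2 with $A$ spanned by $o$, $v$ and $w$, and then use the triangle inequality in $\ell^2$. This gives
$$B(v_i)\le\sum_{\text{intervals }U\ni i}|U|\lambda^{|U|-1}\prod_{j\in U}x_j.$$
Hence $B(v_i)\le2m^{1/20}$ if $v_i$ is quiet, and in all cases $B(o)\le2m^{r/1000}$.

*Step 3: a branching process.* Apply the first version of Lemma 2.1 to the $k$ quiet edges. The copies form a multitype branching process. Suppose a copy starts at $x$, and let $L$ be the time for which it occupies a quiet vertex $u$. Given the tree, $EL\le g(x,u)\le B(u)$, and by (2.3),
$$EL^2\le2\int_0^\infty t\,\pi_t(x,u)\,dt\le2B(x)B(u).$$
Each copy has at most two exits, and it produces offspring at rate $\lambda$ while an exit is infected. With $\theta=6\lambda m^{1/20}$, the first two factorial moments of its number of offspring are therefore at most $\theta$ and $\theta^2$. For the initial copy there is an extra factor $m^{r/1000}$.

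Call a subtree of the family tree *binary* if it contains the initial copy and each of its members has at most two children in it. There are at most $4^t$ shapes with $t$ edges. So the expected number of binary subtrees with $t$ edges is at most $m^{r/1000}(4\theta)^t$.

*Step 4: counting.* Label each copy by the index $1,\dots,k$ of the quiet edge crossed at its birth, and give the initial copy the label 0. The labels of a parent and its child differ by at most 1. On our event, every positive label occurs at least twice.

Take a line of descent $\gamma$ ending at label $k$, and let $n\ge k$ be its length. At least $2k-n$ positive labels occur only once on $\gamma$, so they also occur off $\gamma$. For each member $e$ of $\gamma$, choose a longest line of descent that leaves $\gamma$ at $e$, and call its length $n_e$. The copies that branch off at $e$ carry at most $3n_e$ different labels. Hence $\sum_en_e\ge(2k-n)/3$.

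These lines together with $\gamma$ form a binary subtree with at least $n+(2k-n)^+/3\ge4k/3$ edges. By Step 3, the probability of this is at most
$$m^{r/1000}(Cm^{-0.95})^{(4/3)(0.92r)}\le C^rm^{-1.16r}.$$
The expected number of paths is at most $Cm^r$, and the lemma follows. □

In particular the root block is finite. Let $R$ be the event that the root sends no active arrow to its fictitious parent. It occurs if the root recovers before sending any arrow, so $P(R)\ge1/3$ on the one-phase tree. Let $P^0$ be the law of the one-phase tree and its process conditioned on $R$, and put
$$a(\lambda)=E^0N.$$

LEMMA 3.3. *Given the history of the root block, the subtrees below its bridges, with their processes started at the arrows on the bridges, are independent with law $P^0$. Thus the blocks descending from each bridge form a Galton–Watson tree with offspring law $P^0(N\in\cdot)$.*

PROOF. Fix a finite subtree $A\ni o$ and a set $\mathcal E$ of edges leaving it. Then $A$ is the root block and $\mathcal E$ is its set of bridges exactly when the following two conditions hold.

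(i) In the process confined to $A$, each edge of $A$ carries at least two active arrows, each edge of $\mathcal E$ carries one, and the other edges from $A$ to its children carry none.

(ii) For each $e\in\mathcal E$, the process started below $e$ by that arrow sends no arrow back along $e$.

Indeed, under either description nothing returns to $A$, so the confined and the full processes agree on $A$. The confined process is independent of the subtrees below $\mathcal E$ and of their graphical representations, including their arrows back along $\mathcal E$. Condition (ii) imposes $R$ separately on each of them. □

PROPOSITION 1. *Let $1<s<\min\{\kappa_0,3\}$ and let $K$ be large. Then for $\lambda\in I$ and for either tree,*
$$E[N^s+(d+1)N+\Theta]\le C.$$
*For $\lambda,\lambda'\in I$, with a constant that may depend on the law of $D$,*
$$|a(\lambda)-a(\lambda')|\le C|\lambda-\lambda'|^{\min\{1,\,2s-2\}}.$$

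PROOF. Apply Lemmas 3.1 and 3.2 with exponents slightly larger than $s$. Hölder's inequality gives

(3.2) $$e_r\equiv\sup_{\lambda\in I}E\big[(1+W_{r+1})^s+V_{r+1}+|M_{r+1}|^{2s};\,d\ge r\big]\le C^{r+1}m^{-cr}.$$

On $\{d<r\}$, the process truncated at depth $r$ has the same root block, with the same history and bridges, as the full process. This is because it lies between the full process and the process confined to that block. So on $\{d=r\}$ we have $N\le W_{r+1}$ and $\Theta\le V_{r+1}$. Summing (3.2) proves the first claim.

Since $a=E[N;R]/P(R)$, it is enough to prove the second claim for $EF$, where $F=\mathbf 1_R$ or $F=N\mathbf 1_R$. Let $F_r$ be the same quantity for the process truncated at depth $r$. Put $\Delta_0=F_1$ and $\Delta_r=F_{r+1}-F_r$ for $r\ge1$, so that $EF=\sum_rE\Delta_r$.

Write $W=1+W_{r+1}$ and $M=M_{r+1}$. Then $|\Delta_r|\le W$, and $\Delta_r=0$ unless $d\ge r$. Moreover, $\Delta_r$ is a function of the active arrows and recoveries of the process truncated at depth $r+1$. The logarithmic derivative in $\lambda$ of the likelihood of that history is $M/\lambda$. So for each $x\ge1$,
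$$\frac{d}{d\lambda}E[\Delta_r;W\le x]=\lambda^{-1}E[\Delta_rM;W\le x].$$
(Differentiate on each finite tree, and then average using the bound that follows.)

Let $s_0=\min\{s,3/2\}$. On $\{W\le x\}$, Young's inequality gives
$$W|M|\le x^{3/2-s_0}\big(W^{s_0}+|M|^{2s_0}\big).$$
On $\{W>x\}$ we have $W\le x^{1-s_0}W^{s_0}$. With $\varepsilon=|\lambda-\lambda'|$, it follows that
$$|E_\lambda\Delta_r-E_{\lambda'}\Delta_r|\le C\big(\varepsilon x^{3/2-s_0}+x^{1-s_0}\big)e_r.$$
Take $x=\varepsilon^{-2}$ and sum over $r$. □

**4. Persistence of infection on trees of stars.** We now show that the moment bounds above are nearly sharp. Work on the one-phase tree. Let $Z_r$ be the number of vertices at depth $r$ that receive an active arrow when the process is confined to depths less than $r$.

PROPOSITION 2. *Let $1<\kappa_0\le2$ and $\eta>0$. If $K$ is large, $D$ is $K$-concentrated and $\kappa=\kappa_0$, then for all large $x$ there is an $r\le C\log x$ such that*
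$$P(Z_r\ge x)\ge x^{-\kappa-\eta}\qquad\text{for all }\lambda\in I.$$

We take $\eta$ small and prove this with $O(\eta)$ in place of $\eta$. In this section constants may depend on $\eta$.

Choose $k>2m$ with $P(D\ge k)\ge e^{-(\kappa+\eta)b}$, where $b=k/m^2$. Since $P(D\ge k)\le m^{-K}$, we have $b\ge(K/3)\log m$. Thus, by increasing $K$, we can make $b$ as large and $(\log k)/b$ as small as we wish.

Let $H_1$ be a star with $k$ leaves, rooted at its center. For $j\ge2$, let $H_j$ consist of a new root joined to the roots of copies of $H_{\lceil j/2\rceil}$ and $H_{\lfloor j/2\rfloor}$. With $l=\lceil\log_2j\rceil$, the tree $H_j$ contains $j$ stars, has height at most $l+1$, and has $n_j\le j(k+2)$ vertices. A *crossing* of a time interval is an infection path that spans it.

The first lemma is a version, with a sharp exponent, of the supermartingale estimates for stars in Chatterjee and Durrett (2009) and Huang and Durrett (2020).

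LEMMA 4.1. *At infection rate $\nu=(1-\eta)\lambda$ and for $t\ge1$, the probability that $H_1$ has no crossing of $[0,t]$ is at most $te^{-(1-6\eta)b}$.*

PROOF. Let $u=(1-\eta)\nu$ and $n_*=\lfloor uk\rfloor$. When $n$ leaves are infected, put $f=(1+u)^{-\min\{n,n_*\}}$ if the center is infected, and $1/\eta$ times this if it is healthy. Let $\mathcal L$ be the generator.

If $n<n_*$ and the center is healthy, then $\mathcal Lf/f=nu-\nu n(1-\eta)=0$. If $n<n_*$ and the center is infected, then
$$\frac{\mathcal Lf}{f}=nu-\frac{\nu(k-n)u}{1+u}+\frac1\eta-1\le-\frac{\eta u\nu k}{2}+\frac1\eta\le0,$$
because $m$ and $b$ are large. If $n\ge n_*$, then $\mathcal Lf\le Ck(1+u)^{-n_*}$.

Start with every vertex infected. Since $f\ge1$ in the empty state, the probability of extinction by time $t$ is at most $Ckt(1+u)^{-n_*}$. Finally $n_*\log(1+u)\ge(1-5\eta)b$ and $Ck\le e^{\eta b}$. □

LEMMA 4.2. *At rate $\lambda$ and for $t\ge1$, the probability that $H_j$ has no crossing of $[0,t]$ is at most $te^{-(1-7\eta)bj}$.*

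PROOF. Let $\lambda_l=(1-\eta2^{-l})\lambda$. We will find numbers $q_j\ge e^{-jk}$ such that the probability in question, at rate $\lambda_l$, is at most $tq_j$. By Lemma 4.1 we can take $q_1=e^{-(1-6\eta)b}$.

Let $j\ge2$, and let $H_{j'}$ and $H_{j''}$ be the two halves of $H_j$. Split the arrows into *old* ones of rate $\lambda_{l-1}$ and *new* ones of rate $\eta2^{-l}\lambda$. Put
$$\theta_j=\Big(\frac{\eta2^{-l}\lambda}{8n_j(2l+2)}\Big)^{2l+2},\qquad t_j=\lceil3jk/\theta_j\rceil.$$
The two halves are independent. So for each $i\ge0$, except with probability $4t_j^2q_{j'}q_{j''}$, at least one of them has a crossing $\gamma_i$ of $[it_j,(i+2)t_j]$ that uses only old arrows. Choose these crossings without looking at the new arrows.

We now link $\gamma_i$ to $\gamma_{i+1}$. Divide their common time interval into $4n_jt_j$ windows of length $1/(4n_j)$. Except with probability $e^{-n_jt_j/3}$, this interval contains at most $2n_jt_j$ recovery marks in $H_j$. In that case at least $t_j$ windows contain no mark at all.

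The diameter of $H_j$ is at most $2l+2$. So in each window without marks, new arrows lead from $\gamma_i$ to $\gamma_{i+1}$ with probability at least $\theta_j$. These events are independent given the old arrows and the marks. Hence the link fails with probability at most $2e^{-jk}$.

If the crossings and links with $i\le t/t_j$ all exist, they form a crossing of $[0,t]$. We may therefore take
$$q_j=12t_j^2q_{j'}q_{j''}.$$
Here $\log(12t_j^2)\le C(l+1)(l+\log k)$. In the recursive construction of $H_j$, the pieces that have a given value $l'\ge1$ of the parameter $l$ are disjoint, and each contains more than $2^{l'-1}$ stars. So there are at most $j2^{1-l'}$ of them. Summing over $l'$ gives
$$\log q_j\le j\log q_1+Cj\log k\le-(1-7\eta)bj.\qquad\square$$

PROOF OF PROPOSITION 2. Fix the law of $D$ and let $j$ be large. Put
$$t=\tfrac12e^{(1-7\eta)bj},\qquad m_0=\lceil m/20\rceil,\qquad n=\lceil\log t/\log m_0\rceil,\qquad r=n+1.$$

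By (2.1), $m\le m/2+2mP(D\ge m/2)+1/m$, so $P(D\ge m/2)\ge1/5$. For large $m$, a Binomial$(\lceil m/2\rceil,1/6)$ variable is at least $m_0$ with probability at least $5/6$. By induction on $n$, the Galton–Watson tree therefore contains a complete $m_0$-ary tree of height $n$ at its root with probability at least $1/6$.

Consider the event that our tree contains $H_j$ at its root, and that a third child of the root carries such an $m_0$-ary tree. Its probability is at least

(4.1) $$\tfrac16\,5^{-j}e^{-(\kappa+\eta)bj}.$$

Condition on a tree of this kind. For large $j$, all of $H_j$ lies at depths less than $r$.

By Lemma 4.2, some vertex of $H_j$ starts an infection that survives in $H_j$ for time $t$ with probability at least $1/(2n_j)$. An infection moves across a given edge in unit time with probability at least $c\lambda$. So the process in $H_j$ started from the root survives for time $t$ with probability at least
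$$(c\lambda)^{l+1}/(2n_j)=e^{-o(j)}.$$

Divide $[0,t]$ into $S=\lfloor t/(l+2+n)\rfloor$ slots of length $l+2+n$. If the process in $H_j$ is alive at the start of a slot, then with probability at least $(c\lambda)^{l+2}$ the root of the $m_0$-ary tree is infected $l+2$ time units later.

From there, call a unit step *successful* if the current vertex sends exactly one arrow to its $m_0$ children, and neither it nor the target has a recovery mark. This has probability $e^{-2}\lambda m_0e^{-\lambda m_0}\ge c$, and the target is uniformly distributed. So with probability at least $\theta=(c\lambda)^{l+2}c^n$, the slot delivers an active arrow to a uniformly distributed leaf of the $m_0$-ary tree.

That tree has at least $t$ leaves. As long as fewer than half of them have been reached, and the process in $H_j$ is alive, each slot reaches a new leaf with conditional probability at least $\theta/2$. Comparison with a binomial variable gives
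$$P_T(\text{survival in }H_j\text{ to time }t,\ Z_r<\theta S/4)\le e^{-\theta S/16}.$$
For large $m$ we have $c^n\ge ct^{-\eta}$, so $\theta S/4\ge t^{1-2\eta}$ for large $j$. Hence $P_T(Z_r\ge t^{1-2\eta})\ge e^{-o(j)}$.

Together with (4.1), this proves the claim for $x=t^{1-2\eta}$. The values of $x$ for consecutive $j$ have bounded ratios, so the claim holds for all large $x$. □

**5. Proofs of Theorems 1 and 2.** From now on the law of $D$ is fixed and constants may depend on it. They do not depend on $\lambda\in I$ or on $h\in[0,1]$.

LEMMA 5.1. *We have $a(\lambda_c)=1$. For $\lambda=\lambda_c+\varepsilon\in I$ with $\varepsilon>0$,*

(5.1) $$\varepsilon/\lambda_c\le a(\lambda)-1\le C\varepsilon^{\min\{1,\,2s-2\}}.$$

PROOF. Blocks are finite, so by Lemma 3.3 survival is possible exactly when $a(\lambda)>1$. By (2.7) and the continuity of $a$, it follows that $a(\lambda_c)=1$. The upper bound then follows from Proposition 1.

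For the lower bound, keep each arrow independently with probability $1/a(\lambda)$. This produces a contact process with rate $\lambda/a(\lambda)$ inside the original one. It can enter a block only if the arrows on all bridges leading to that block have been kept. The blocks with this property form critical Galton–Watson trees, which are finite. So $\lambda/a(\lambda)\le\lambda_c$. □

Place *field marks* at rate $h$ on the time line of each vertex. Call the infection *successful* if it meets a field mark or infects infinitely many vertices. By (1.1), success has probability $\rho(\lambda,h)$. Let $\rho_0$ be its probability under $P^0$. Lemma 3.3 gives
$$1-\rho_0=E^0\big[e^{-h\Theta}(1-\rho_0)^N\big],$$
and for either tree the probability of success is $1-E[e^{-h\Theta}(1-\rho_0)^N]$. Since $\rho_0\ge ch$, Proposition 1 shows that this probability lies between $c\rho_0$ and $C\rho_0$. So it is enough to estimate $\rho_0$.

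Let $\Psi(x)=E^0[Nx-1+(1-x)^N]$, and write $a=a(\lambda)$. The equation for $\rho_0$ can be rearranged as
$$\Psi(\rho_0)=(a-1)\rho_0+E^0\big[(1-\rho_0)^N(1-e^{-h\Theta})\big].$$
The last term lies between $ch$ and $Ch$, because $P^0(N=0,\Theta\ge1)\ge c$ and $E^0\Theta\le C$.

The quantity $Nx-1+(1-x)^N$ is nonnegative. It is at most $\min\{Nx,(Nx)^2\}$, and it is at least $x^2$ when $N\ge2$. Since $P^0(N\ge2)\ge c$, we obtain for $\lambda\ge\lambda_c$

(5.2) $$c\rho_0^2\le(a-1)\rho_0+h\le C\rho_0^{\min\{s,2\}}.$$

In particular, $\rho_0\to0$ as $\lambda\downarrow\lambda_c$ and $h\downarrow0$.

PROOF OF THEOREM 2. Take $2<s<\min\{\kappa_0,3\}$. By (5.2), $(a-1)\rho_0+h$ is comparable to $\rho_0^2$. By (5.1), $a-1$ is comparable to $\varepsilon$. Now set $h=0$ or $\varepsilon=0$. □

For Theorem 1 we must improve the left side of (5.2). The idea is that a long-lived region gives rise to two successful branches, and that near the threshold this cannot happen often.

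LEMMA 5.2. *On the one-phase tree, let $X_n$ be the number of vertices $v$ at depth $n$ such that the infection meets a field mark in $T_v$ or infects infinitely many vertices of $T_v$. For $\lambda\ge\lambda_c$ and $r\ge1$,*
$$P(X_r\ge2)\le Cr\big((a-1)\rho_0+h\big).$$

PROOF. Let $Q=P(X_r\ge2)$. Since $Q\le C\rho_0$, we may assume that $r(a-1)\le1$. Choose an integer $n_0\ge r$ with $n_0(a-1)\le1$.

Let $\mu_n$ be the expected number of vertices at depth $n$ that are ever infected. Let $F_n$ be the number of vertices at depth $n$ at which the infection meets a field mark.

The first arrow into a vertex $v$ starts an independent copy of the whole process in $T_v$, and the true process dominates this copy. So the expected number of vertices at depth $n$ that have at least two descendants counted by $X_{n+r}$ is at least $\mu_nQ$. If a vertex counted by $X_n$ has no such descendant, then the infection meets a field mark in its subtree at a depth in $[n,n+r)$. Therefore
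$$EX_{n+r}-EX_n\ge\mu_nQ-\sum_{i=n}^{n+r-1}EF_i.$$
Summing over $0\le n\le n_0$ gives

(5.3) $$Q\sum_{n\le n_0}\mu_n\le r\max_{n\le2n_0}EX_n+r\sum_{i\le2n_0}EF_i.$$

We estimate the three quantities in (5.3) with the tree of blocks. Generation $i\ge1$ of that tree has mean size $a^{i-1}EN$, which lies between $c$ and $C$ for $i\le2n_0$.

A vertex at depth $i$ belongs to a block of generation at most $i$. The expected number of field marks met in a block is at most $Ch$. So the last sum in (5.3) is at most $Chn_0$.

The subtree of a vertex counted by $X_n$ contains either a field mark met in a block of generation less than $n$, or the top vertex of a block of generation $n$ from which the infection is successful. Different vertices have disjoint subtrees. Hence $EX_n\le C(\rho_0+hn_0)$ for $n\le2n_0$.

Finally, since $E[(d+1)N]\le C$, the depths of the top vertices of the blocks in generation $i$ have expected sum at most $Ci$. By Markov's inequality, the expected number of these vertices with depth at most $C'i$ is at least $c$, for a suitable constant $C'$. Summing over $i\le n_0/C'$, and using $\mu_0=1$, gives $\sum_{n\le n_0}\mu_n\ge cn_0$.

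Thus (5.3) gives $Q\le Cr(\rho_0/n_0+h)$. Take $n_0=\lfloor1/(a-1)\rfloor$ if $a>1$, and let $n_0\to\infty$ if $a=1$. □

PROOF OF THEOREM 1. Take $s<\kappa$ close to $\kappa$, take $\eta'>0$ small, and let $K$ be large enough for Propositions 1 and 2. By (2.7), $0<\lambda_c<\infty$. Let $\lambda=\lambda_c+\varepsilon$, where $\varepsilon,h\ge0$ are small and not both 0. Then $\rho_0$ is positive and small.

Condition on the first $r$ generations of the one-phase tree and on the process confined to depths less than $r$. The $Z_r$ vertices reached at depth $r$ start independent copies of the process in their subtrees, and each copy is successful with probability at least $c\rho_0$. So for a large constant $C_1$,
$$P(X_r\ge2)\ge\tfrac12P(Z_r\ge C_1/\rho_0).$$
By Proposition 2, there is an $r\le C\log(1/\rho_0)$ for which the right side is at least $c\rho_0^{\kappa+\eta'}$. Combining this with Lemma 5.2 and (5.2), and absorbing the logarithm, we get

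(5.4) $$c\rho_0^{\kappa+2\eta'}\le(a-1)\rho_0+h\le C\rho_0^{s}.$$

When $\varepsilon=0$ we have $a=1$, so
$$ch^{1/s}\le\rho_0\le Ch^{1/(\kappa+2\eta')}.$$
When $h=0$, divide (5.4) by $\rho_0$ and use (5.1) to get
$$c\varepsilon^{1/(s-1)}\le\rho_0\le C\varepsilon^{\min\{1,\,2s-2\}/(\kappa-1+2\eta')}.$$
As $s\uparrow\kappa$ and $\eta'\downarrow0$, the four exponents tend to $1/\kappa$, $1/\kappa$, $1/(\kappa-1)$ and $\min\{1/(\kappa-1),2\}$. Choose $s$ and $\eta'$ so that each exponent is within $\eta/2$ of its limit. Since $\rho(\lambda,h)$ is comparable to $\rho_0$, the theorem follows. □
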